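\documentclass[12pt,reqno]{amsart}
\usepackage[headings]{fullpage}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[colorlinks=true,linkcolor=blue,citecolor=blue]{hyperref}

\newtheorem{theorem}{Theorem}[section]
\theoremstyle{definition}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{question}[theorem]{Question}
\newtheorem{example}[theorem]{Example}

\newcommand{\g}{\mathfrak{g}}
\newcommand{\gl}{\mathfrak{gl}}
\newcommand{\fsl}{\mathfrak{sl}}
\newcommand{\osp}{\mathfrak{osp}}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Sk}{\mathrm{Sk}}
\newcommand{\Dr}{\mathrm{Dr}}
\newcommand{\Hom}{\operatorname{Hom}}
\newcommand{\End}{\operatorname{End}}
\newcommand{\cC}{\mathcal{C}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cN}{\mathcal{N}}
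\newcommand{\cS}{\mathcal{S}}
\newcommand{\cW}{\mathcal{W}}
\newcommand{\cR}{\mathcal{R}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\UU}{\mathbb{U}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\kk}{\Bbbk}
\newcommand{\ra}{\mathsf{a}}
\newcommand{\rb}{\mathsf{b}}
\newcommand{\ad}{\triangleright}
\newcommand{\one}{\mathbf{1}}

\begin{document}
\title{Skein modules of quantum supergroups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\thanks{{\em Keywords and phrases}: skein modules, 3-manifolds, Lie superalgebras, webs, finiteness conjecture, integrals.}

\begin{abstract}
We prove that for a Lie superalgebra of type I and generic $q$, the admissible skein module of every closed 3-manifold is isomorphic to the ordinary skein module for the even part. This expresses the dimensions of the $\gl_{m|n}$-skein modules, and of the skein modules of $\fsl_{2|1}$-webs, in terms of those for $\GL_N$. We also prove the analogue of Witten's finiteness conjecture for quantum supergroups, including the orthosymplectic and exceptional ones, with an explicit bound.
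\end{abstract}

\maketitle
{\footnotesize\tableofcontents}

\section{Introduction}

Skein modules entered topology more than thirty years ago through the work of Przytycki~\cite{Pr} and Turaev~\cite{Tu}. For a closed 3-manifold, the first question about them is Witten's: is the skein module finite dimensional when $q$ is generic? Gunningham--Jordan--Safronov~\cite{GJS} studied it for all reductive groups by deformation quantization. As noted in~\cite{Be}, their argument applies to a completion of the skein module. For the Kauffman bracket, finiteness is a theorem of Belletti--Detcherry~\cite{BD} and Jordan--Romaidis~\cite{JR}. Belletti~\cite{Be} gives dimension bounds and announces work on higher rank.

The representation category of a quantum supergroup is in general neither semisimple nor finite. The appropriate object is then the admissible skein module of Costantino--Geer--Patureau~\cite{CGP}, who raised the question of its finite dimensionality for infinite categories. For finite ribbon categories it is finite dimensional by~\cite{CGHP}. Recently Garoufalidis--Yu~\cite{GY} presented this module for $\fsl_{2|1}$ by trivalent webs, and computed it for the ball and for $S^3$.

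The purpose of this paper is to treat all closed 3-manifolds. We identify the skein module in type~I, and we settle the finiteness question in all types.

\subsection{Admissible skein modules}

Throughout, $M$ is a closed connected oriented 3-manifold, and $\g$ is a reductive Lie algebra or one of
\[
\gl_{m|n},\quad \fsl_{m|n}\ (m\ne n),\quad \osp_{m|2n},\quad D(2,1;\alpha),\quad G(3),\quad F(4).
\]
Let $\cC$ be the ribbon category of finite dimensional $U_q(\g)$-modules with weights in a lattice $\Pi$, over a field $\kk$ of rational functions. The precise hypotheses are given in Section~\ref{sub.cat}.

The skein module $\Sk_\cC(M)$ is spanned by the $\cC$-colored ribbon graphs in $M$ that have at least one edge with a projective color. The relations are those of the Reshetikhin--Turaev functor in a ball, imposed whenever some projective edge is not contained in the ball~\cite{CGP}. For semisimple $\cC$ this is the usual skein module.

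\subsection{Skeins and the even part}

The superalgebras of type~I are $\gl_{m|n}$, $\fsl_{m|n}$ and $\osp_{2|2n}$. For these, let $\cC_0$ be the category attached to the even part $\g_0$ and the same lattice. It is semisimple. Restriction $\cC\to\cC_0$ does not preserve the braiding, so it induces no map of skein modules. Nevertheless we have the following.

\begin{theorem}\label{thm.1}
If $\g$ is of type I, then for every $M$ there is an isomorphism
\[
\Sk_\cC(M)\cong\Sk_{\cC_0}(M).
\]
\end{theorem}

Write $\Sk_{\GL_N}(M)$ for the usual $\GL_N$-skein module over $\mathbb{Q}(q)$.

\begin{corollary}\label{cor.dim}
(1) For $\g=\gl_{m|n}$ and $\Pi=\Z^{m+n}$,
\[
\dim\Sk_\cC(M)=\dim\Sk_{\GL_m}(M)\cdot\dim\Sk_{\GL_n}(M).
\]
(2) Let $\Lambda$ be a color lattice of rank $r+1$ in the sense of~\cite{GY}. Over its field $k_\Lambda$, the skein module of $\fsl_{2|1}$-webs in $M$ has dimension
\[
|\mathrm{Tors}\,H_1(M;\Z)|^r\cdot\dim\Sk_{\GL_2}(M).
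\]
\end{corollary}

\begin{example}
By~\cite[Thm.~1.3]{GJV}, $\dim\Sk_{\GL_N}(T^3)$ is the number $p(N)$ of partitions of $N$. Hence the $\gl_{m|n}$-skein module of the 3-torus has dimension $p(m)p(n)$. The $\fsl_{2|1}$-webs in $T^3$ span a 2-dimensional space, for every color lattice.
\end{example}

\subsection{Finiteness}

Every $M$ is obtained by surgery on the closure of a framed pure braid~\cite{Li}. A braid with $g$ strands gives a Heegaard diagram of genus $g$, described in Section~\ref{sec.skein}. Let $\ell\ge1$ bound the number of points in which a curve of one of its two systems meets a curve of the other.

\begin{theorem}\label{thm.2}
For every $\g$ as above and every $M$, the skein module $\Sk_\cC(M)$ is finite dimensional. More precisely, there are constants $C$ and $d$, depending only on $\cC$, such that
\[
\dim\Sk_\cC(M)\le(Cg\ell)^{dg}.
\]
\end{theorem}

The proof does not use any earlier finiteness theorem. It covers reductive $\g$, so the dimensions in Corollary~\ref{cor.dim} are finite.

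\begin{remark}
The isomorphism of Theorem~\ref{thm.1} is built from a surgery presentation, and we do not claim that it is independent of that choice. Its construction needs $\g_0$ to be a Levi subalgebra, which fails outside type~I.
\end{remark}

\begin{question}
Is there an analogue of Theorem~\ref{thm.1} for the remaining superalgebras?
\end{question}

\subsection{Webs and integrals}

In~\cite[Sec.~3]{GY}, each crossing is traded for trivalent webs with vertices of two kinds, $+$ and $-$. The webs are reduced to normal forms, and the normal forms are shown to be independent by applying the Reshetikhin--Turaev functor, so that confluence never has to be checked. Our argument has a similar shape, relative to the even part. A crossing of $\cC$ becomes a crossing of $\cC_0$ together with a rung joining a $+$ vertex to a $-$ vertex. In the exterior of a surgery braid, the resulting webs have a normal form with one vertex of each sign on each strand. The handle slides then kill every normal form whose vertices are not of top degree, and what remains is the skein module of $\cC_0$.

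Several ideas are borrowed. Reading handle slides as the equations of an integral goes back to Hennings~\cite{He}. Lemma~\ref{lem.trace} is a version of Radford's results on integrals of factorizable Hopf algebras~\cite{Ra}. The skeins of a handlebody are described as in~\cite{Al,Ma,GJS}. Theorem~\ref{thm.1} is what one would expect from the philosophy of Witt equivalence~\cite{DMNO,BJSS}, although we use no result of that theory. The growth argument for Theorem~\ref{thm.2} is modeled on Bernstein's theory of holonomic modules~\cite{Ber}.

\section{$U_q(\g)$ and its representation theory}

\subsection{The category of representations}\label{sub.cat}

Let $\alpha_i$ be the simple roots of $\g$. Let $\Pi$ be a free abelian group of finite rank containing the roots. We assume that the parity of roots extends to a homomorphism $|\cdot|:\Pi\to\Z/2$, and that the invariant form extends to $\Pi$. The field $\kk$ is a field of rational functions over $\mathbb{Q}$ in finitely many variables, and every $q^{(\mu,\nu)}$ is a Laurent monomial in them. Put
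\[
\chi(\mu,\nu)=(-1)^{|\mu||\nu|}q^{(\mu,\nu)}.
\]

The parity of a weight vector is taken to be the parity of its weight. We absorb the Koszul signs into the Cartan generators. Then $U=U_q(\g)$ is an ordinary Hopf algebra, generated by $E_i$, $F_i$ and grouplike elements $K_\nu$ for $\nu\in\Pi$, with
\[
\Delta E_i=E_i\otimes1+K_{\alpha_i}^{-1}\otimes E_i,\qquad
\Delta F_i=F_i\otimes K_{\alpha_i}+1\otimes F_i.
\]
The objects of $\cC$ are the finite dimensional $\Pi$-graded modules on which $K_\nu$ acts in weight $\mu$ by $\chi(\nu,\mu)$. We make two assumptions.
\begin{itemize}
\item[(a)] The form on $\Pi$ becomes nondegenerate after some substitution of the variables by powers of a single variable.
\item[(b)] There is $V\in\cC$ whose weights span $\Pi\otimes\mathbb{Q}$, and on which no $E_i$ or $F_i$ acts by zero.
\end{itemize}
For example, one can take $\Pi=\Z^{m+n}$ for $\gl_{m|n}$, or the root lattice when $\g$ is simple. For $D(2,1;\alpha)$, either $\alpha$ is rational or $q^\alpha$ is a second variable.

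We use the following standard facts~\cite{KT,Ya}.
\begin{itemize}
\item[(U1)] There are triangular decompositions $U=U^+U^0U^-=U^-U^0U^+$. The algebras $U^\pm$ have PBW bases, hence polynomial growth.
\item[(U2)] $U^\pm$ are Nichols algebras. That is, a nonzero element of height $h$ has a nonzero component in its $h$-fold coproduct with exactly one generator $E_i$ (respectively $F_i$) in each factor.
\item[(U3)] $\cC$ is a ribbon category with braiding $c=\mathrm{flip}\circ R$. Here $R=(\sum_bu_b\otimes v_b)\chi$ for homogeneous bases $u_b$ of $U^+$ and $v_b$ of $U^-$, of opposite weights. The pivot $\mathsf g$ acts in weight $\mu$ by $(-1)^{|\mu|}q^{\pm(2\rho,\mu)}$.
\end{itemize}

\subsection{The Drinfeld map}

Let $\cO$ be the Hopf algebra of matrix coefficients of $\cC$. Its dual $\hat U$ is the algebra of natural endomorphisms of the forgetful functor. We use Sweedler's notation, and write $R=\ra\otimes\rb=\ra'\otimes\rb'$, with the sums omitted. These sums are finite on any pair of modules. Put
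\[
u\ad x=u_1xS(u_2),\qquad x\triangleleft u=S(u_1)xu_2.
\]
The identities $(\Delta\otimes1)R=R_{13}R_{23}$ and $(1\otimes\Delta)R=R_{13}R_{12}$ give
\begin{equation}\label{eq.conj}
R^{-1}(x\otimes1)R=(x\triangleleft\ra)\otimes\rb,\qquad
R_{21}(1\otimes x)R_{21}^{-1}=\rb\otimes(\ra\ad x).
\end{equation}
If $T=T'\otimes T''$ commutes with the coproduct of a Hopf subalgebra, then for $u$ in that subalgebra
\begin{equation}\label{eq.inv}
(T'\triangleleft u)\otimes T''=T'\otimes(u\ad T'').
\end{equation}

Let $Q=R_{21}R$ and $\Dr(\varphi)=(\varphi\otimes1)Q$ for $\varphi\in\cO$. Since
\begin{equation}\label{eq.DQ}
(1\otimes\Delta)Q=R_{21}Q_{13}R_{12}=Q_{12}R_{12}^{-1}Q_{13}R_{12},
\end{equation}
Equations~\eqref{eq.conj} and~\eqref{eq.inv} give
\begin{equation}\label{eq.DDr}
\Delta\Dr(\varphi)=\Dr(\varphi_1)\rb\otimes\big(\ra\ad\Dr(\varphi_2)\big).
\end{equation}

Fix a norm on $\Pi\otimes\mathbb{R}$. Let $\cO_N$ be spanned by the matrix coefficients of the modules whose weights have norm at most $N$. It is a subcoalgebra stable under $S$. Put $A=\Dr(\cO)$ and $A_N=\Dr(\cO_N)$.

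Pictorially, $\Dr(\varphi)$ is a matrix entry of a meridian loop around a strand. Two loops make one loop colored by the tensor product, and reversing a loop dualizes its color. Therefore $A_N$ is stable under $\ad$, we have $A_NA_{N'}\subset A_{N+N'}$, and
\[
\Dr^-(\varphi):=(\varphi\otimes1)Q^{-1}\in A_N\qquad\text{for }\varphi\in\cO_N.
\]

\begin{lemma}\label{lem.nondeg}
There are integers $d,c_0\ge1$ such that the following hold for $N\ge1$.

(1) $\dim\cO_N=O(N^d)$.

(2) If $0\ne\varphi\in\cO_N$, then $\psi(\Dr\varphi)\ne0$ for some $\psi\in\cO_{c_0N}$.
\end{lemma}

\begin{proof}
Let $1_\mu\in\hat U$ be the projection to weight $\mu$. By (U1), an element $\varphi\in\cO_N$ is determined by the numbers $\varphi(v_a1_\mu u_b)$. These vanish unless $\|\mu\|\le N$ and $u_b,v_a$ have height $O(N)$. This proves (1).

By (U3),
\[
\Dr(\varphi)=\sum_{a,b,\mu}c_{ab\mu}\,\varphi(v_a1_\mu u_b)\,u_aK_{2\mu-\mathrm{wt}(u_b)}v_b
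\]
with nonzero scalars $c_{ab\mu}$. So $x=\Dr(\varphi)$ is a nontrivial combination of elements $u_aK_\nu v_b$ in which the heights and $\|\nu\|$ are $O(N)$. We show that $x$ acts nontrivially on $V^{\otimes k}$ for some $k=O(N)$.

Let $h$ be the largest height of a $u_a$ that occurs. Among the terms that attain it, let $h'$ be the largest height of a $v_b$. Let $x$ act on $V^{\otimes h}\otimes Y\otimes V^{\otimes h'}$. In each of the first $h$ factors take a nonzero matrix entry of some $E_i$ between weight vectors, and in each of the last $h'$ factors one of some $F_i$.

The first $h$ factors use up all the available generators $E_i$, one each, and the last $h'$ factors then use up all the generators $F_i$. So only terms of heights $(h,h')$ contribute, and the resulting operator on $Y$ has the form $p=\sum p_\nu K_\nu$ with $\|\nu\|=O(N)$. By (U2), the indices $i$ can be chosen so that not all $p_\nu$ vanish.

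Let $\mu_1,\dots,\mu_t$ be weights of $V$ forming a basis of $\Pi\otimes\mathbb{Q}$. We claim that $p$ is nonzero on some weight $2\sum k_j\mu_j$ with $0\le k_j=O(N)$. It suffices to show that the matrix $\big(\prod_jq^{2k_j(\nu,\mu_j)}\big)_{\nu,k}$ has independent rows, and this may be checked after the substitution in (a). Then $\nu\mapsto(q^{2(\nu,\mu_j)})_j$ embeds the relevant $\nu$ in a grid with $O(N)$ values in each coordinate, and the claim follows from Lagrange interpolation. Taking $Y=V^{\otimes2\sum k_j}$ proves (2).
\end{proof}

In particular $\Dr$ is injective. It follows that a module whose double braiding with every object is trivial has constant matrix coefficients, so $U$ acts trivially on it.

\subsection{Superalgebras of type I}\label{sub.typeI}

In this subsection $\g$ is of type~I, and we choose simple roots of which exactly one is odd. Let $U_0\subset U$ be generated by $U^0$ and the even $E_i,F_i$. Its category of modules $\cC_0$ satisfies (a) and (b). We mark the objects attached to it by a $0$, as in $R_0$, $c^0$, $\hat U_0\subset\hat U$ and $A^0=\Dr_0(\cO^0)$.

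Let $s$ be the number of positive odd roots and $2\rho_1$ their sum. Let $\varsigma$ and $\kappa$ act in weight $\mu$ by $(-1)^{|\mu|}$ and $q^{(2\rho_1,\mu)}$. Both are central grouplike elements of $\hat U_0$, and $\mathsf g=\mathsf g_0\kappa^{\pm1}$. Moreover $\kappa^{\pm2}\in A^0$, since these are the double braidings with the one dimensional modules of weights $\pm2\rho_1$.

The product formula for $R$ holds for every normal ordering of the positive roots~\cite{KT}. Putting the even roots first, or last, we obtain
\begin{equation}\label{eq.Theta}
R=R_0\Theta,\qquad R_{21}=\Theta^*R_{0,21},\qquad
\Theta=\sum_I\bar e_I\otimes f_I,\qquad\Theta^*=\sum_I\bar f_I\otimes e_I.
\end{equation}
Here $I$ runs over the sets of positive odd roots. Up to nonzero scalars and factors $K_\nu$, the elements $e_I,\bar e_I$ are ordered products of the root vectors for $I$, and $f_I,\bar f_I$ are ordered products of those for $-I$.

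Let $N^+,N^-,\bar N^+,\bar N^-$ be the spans of the $e_I,f_I,\bar e_I,\bar f_I$, graded by $|I|$. Let $e\in N^+_s$ and $f\in N^-_s$ be the elements of top degree. The spaces $\bar N^\pm$ are quantum exterior algebras. Their multiplication into the top degree is a perfect pairing, as it is at $q=1$.

By the PBW theorem, $U=\bigoplus e_IU_0f_J=\bigoplus\bar f_IU_0\bar e_J$. Modules coinduced from $U_0$ are finite dimensional. Hence both maps $\varphi\mapsto\varphi(e_I\,\cdot\,f_J)$ and $\varphi\mapsto\varphi(\bar f_I\,\cdot\,\bar e_J)$ are bijections $\cO\to\bigoplus_{I,J}\cO^0$. Together with $Q=\Theta^*Q_0\Theta$, this gives
\begin{equation}\label{eq.PBW}
\hat U=\bigoplus_{I,J}e_I\hat U_0f_J,\qquad A=\bigoplus_{I,J}e_IA^0f_J.
\end{equation}

\begin{lemma}\label{lem.N}
(1) The spaces $N_p^\pm$ are stable under $U_0\,\ad$, and
\[
\Delta N_p^+\subset\sum_kN_k^+\hat U_0\otimes N^+_{p-k},\qquad
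\Delta N_p^-\subset\sum_k\hat U_0N_k^-\otimes N^-_{p-k}.
\]
For $x=e$ or $x=f$, the term of $\Delta x$ with $k=0$ is $\varsigma^s\kappa^{\pm1}\otimes x$.

(2) Define $\partial_Ie\in N^+$ by taking the coefficient of $e_I$ in the first factor of $\Delta e$ and applying the counit of $\hat U_0$. Define $\partial_If$ in the same way. Then the $\partial_Ie$ and the $\partial_If$ with $|I|=k$ are bases of $N^+_{s-k}$ and $N^-_{s-k}$.
\end{lemma}

\begin{proof}
$\Theta$ commutes with $\Delta U_0$. By~\eqref{eq.inv}, $N^-$ is stable under $\ad$ and $\bar N^+$ under $\triangleleft$. By~\eqref{eq.conj},
\[
(1\otimes\Delta)\Theta=R_{0,12}^{-1}\Theta_{13}R_{0,12}\Theta_{12}
=\sum_{I,J}(\bar e_I\triangleleft\ra_0)\bar e_J\otimes\rb_0f_J\otimes f_I.
\]
This proves (1) for $N^-$, since the top degree of $\bar N^+$ is one dimensional of weight $2\rho_1$. It also shows that $\partial_J$ is the transpose of right multiplication by $\bar e_J$, so (2) follows from the perfect pairing. For $N^+$, argue in the same way from $(1\otimes\Delta)\Theta^*=\Theta^*_{12}R_{0,21}\Theta^*_{13}R_{0,21}^{-1}$.
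\end{proof}

\section{Skein theory}\label{sec.skein}

In this section $\g$ is arbitrary. If $\cC$ had no nonzero projective object, its skein modules would vanish. So we assume that it has one, and then every object is a quotient of a projective.

\subsection{Skeins in the exterior of a braid}

Let $\beta\subset D^2\times[0,1]$ be a framed pure braid with $g\ge1$ strands, and let $W$ be its exterior. Fix a small disk, the \emph{gate}, at the bottom of the left wall of the cylinder. Let $\UU=(\cO^{\otimes g})^*$ be the algebra of natural endomorphisms of $V_1\otimes\dots\otimes V_g$, for $V_i\in\cC$. The algebra $U$ acts on it by $\ad$ through the iterated coproduct. The braid defines an invariant unit $\Phi\in\UU$.

Consider a ribbon graph in $W$ with one end at the gate, colored by $Y$. Coloring the strands of $\beta$ by the $V_i$, the Reshetikhin--Turaev functor gives natural morphisms $Y\otimes V_1\otimes\dots\otimes V_g\to V_1\otimes\dots\otimes V_g$. These form a module map $Y\to\UU$, whose values we call the \emph{entries} of the graph.

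Let $\sigma_j$ be the automorphism of $\UU$ given by conjugation with the braiding that carries the first strand to position $j$, in front of the others. For $x\in A$ put $x^{[j]}=\sigma_j(x\otimes1\otimes\dots\otimes1)$. By~\eqref{eq.conj},
\begin{equation}\label{eq.dress}
x^{[j]}=\Delta^{(j-1)}(\rb)\otimes(\ra\ad x)\otimes1\otimes\dots\otimes1,
\end{equation}
where $\Delta^{(j-1)}$ is the coproduct with $j-1$ factors. Thus $\Dr(\varphi)^{[j]}$ is an entry of a meridian of the $j$-th strand whose ends run to the gate in front of the other strands. Put
\[
\cA_m=A_m^{[1]}\cdots A_m^{[g]},\qquad\cA=\bigcup_m\cA_m,\qquad
\cN_m=\Phi\cA_m,\qquad\cN=\Phi\cA.
\]

The handlebody $W$ is cut into a ball by $g$ disks dual to the meridians at the bottom. A graph can be cut along these disks and reassembled from one meridian for each disk and a coupon at the gate. Hence $\cN$ is the span of the entries of all graphs in $W$. The entries lie in $\cN_m$ if, for each disk, the tensor product of the colors that cross it has weights of norm at most $m$. In particular $\cA$ is an algebra, $\cA_m\cA_{m'}\subset\cA_{m+m'}$, and $\cN=\cA\Phi$.

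Write $\Sk(W;P)$ for the skein module of graphs with one end at the gate, colored by $P$.

\begin{lemma}\label{lem.W}
(1) If $Y,Z\subset A$ are stable under $\ad$ and $i\ne j$, then $Y^{[i]}Z^{[j]}=Z^{[j]}Y^{[i]}$.

(2) The map $\cO^{\otimes g}\to\cA$ sending $\varphi^1\otimes\dots\otimes\varphi^g$ to $\Dr(\varphi^1)^{[1]}\cdots\Dr(\varphi^g)^{[g]}$ is bijective.

(3) For projective $P$, taking entries gives $\Sk(W;P)\cong\Hom(P,\cN)$.
\end{lemma}

\begin{proof}
For $i<j$, Equation~\eqref{eq.dress} gives $z^{[j]}y^{[i]}=(\rb\ad y)^{[i]}(\ra\ad z)^{[j]}$, and $R$ is invertible on $Z\otimes Y$. This proves (1).

For (2), let $y$ act on the first $g-1$ strands. The map $y\otimes x\mapsto yx^{[g]}$ equals $y\otimes x\mapsto y\Delta^{(g-1)}(\rb)\otimes(\ra\ad x)$, which is injective because $R$ is invertible. Now use induction and the injectivity of $\Dr$.

For (3), cutting along the disks identifies $\Sk(W;P)$ with the coend of the spaces $\Hom(P,\bigotimes_iX_i^*\otimes X_i)$ over $X_1,\dots,X_g\in\cC$; see~\cite[Sec.~2]{GJS}. Since $\Hom(P,-)$ is exact, this coend is $\Hom(P,\cO^{\otimes g})$. Now apply (2).
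\end{proof}

\subsection{Surgery and integrals}

Let $M$ be the result of surgery on the closure of $\beta$, and let $M^\circ$ be $M$ with a ball removed. Then $M^\circ$ is obtained from $W$ by attaching 2-handles along $g$ curves. The $j$-th curve runs up the $j$-th strand following its framing, across the top disk in front of the other strands, down the left wall next to the gate, and back across the bottom disk. These curves and the boundaries of the cutting disks form the Heegaard diagram of Theorem~\ref{thm.2}.

Let $\Delta_1$ be the coproduct in the first factor of $\UU$, and put
\[
D_j=(1\otimes\sigma_j)\,\Delta_1\,\sigma_j^{-1},\qquad D_j(n)=n_{(-1)}\otimes n_{(0)}.
\]
This is a coaction of $\hat U$ and an algebra homomorphism. Evaluating its first factor on $X\in\cC$ amounts to adding to a graph a copy of the $j$-th curve, colored by $X$ and cut open at the gate. Hence
\begin{equation}\label{eq.growth}
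(\psi\otimes1)D_j(\cN_m)\subset\cN_{m+\ell k}\qquad\text{for }\psi\in\cO_k.
\end{equation}
For the trivial braid the curves miss the cutting disks, so $D_j(\cA_m)\subset\hat U\otimes\cA_m$.

\begin{definition}
An \emph{integral} is a $U$-invariant linear form $\lambda$ on $\cN$ such that
\begin{equation}\label{eq.int}
(1\otimes\lambda)D_j(n)=\lambda(n)1\qquad(n\in\cN,\ 1\le j\le g).
\end{equation}
\end{definition}

\begin{proposition}\label{prop.surgery}
There is a quotient $\cS$ of $\cN$ whose dual is the space of integrals, and
\[
\Sk_\cC(M)\cong\cS\otimes\Sk_\cC(S^3).
\]
The space $\Sk_\cC(S^3)$ has dimension at most one. It has dimension one if $\g$ is reductive or of type~I.
\end{proposition}

\begin{proof}
For projective $P$, the space $\Sk(M^\circ;P)$ is the quotient of $\Sk(W;P)$ by handle slides. An edge colored by $X$ that is about to slide can first be pulled to the gate, where it becomes a short arc in front of the other edges. So all slides are described by pairs of module maps
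\[
t,\ t_j:X^*\otimes\cN\otimes X\longrightarrow\cN.
\]
Here $t$ adds the short arc, and $t_j(\xi\otimes n\otimes x)=\xi(n_{(-1)}x)\,n_{(0)}$ adds the $j$-th curve. Let $\cS$ be the quotient of $\cN$ by the images of all the maps $t_j-t$. By Lemma~\ref{lem.W}(3), $\Sk(M^\circ;P)=\Hom(P,\cS)$.

The boundary of $M^\circ$ is a sphere, so the short arc can be swept over it and brought behind the other edges. Thus $\cS$ has trivial double braiding with every $X$, and $U$ acts trivially on $\cS$ by Lemma~\ref{lem.nondeg}. An invariant form $\lambda$ satisfies $\lambda t(\xi\otimes n\otimes x)=\xi(x)\lambda(n)$. Therefore $\cS^*$ is the space of integrals.

Next, filling in the ball gives a map
\begin{equation}\label{eq.coend}
\int^{P}\Hom(\one,P)\otimes\Sk(M^\circ;P)\longrightarrow\Sk_\cC(M),
\end{equation}
where the coend is over projective objects. To invert it, move a graph off the ball, choose a projective edge, and pull it to the gate along a path. This produces an end colored by $P\otimes P^*$, which we pair with the coevaluation. Given two such choices, we may pull along both paths at once, and the coend relation identifies the result with each of the two. A skein relation is respected, because we may pull an edge that lies outside its ball. So~\eqref{eq.coend} is bijective. Since $\cS$ is a trivial module, the left side is $\cS\otimes\int^P\Hom(\one,P)\otimes\Hom(P,\one)$, and the second factor is $\Sk_\cC(S^3)$.

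Every map $P\to\one$ factors through the projective cover $P_\one$. So $\Sk_\cC(S^3)$ is a quotient of $\Hom(\one,P_\one)$. This space has dimension at most one, because $P_\one$ is an indecomposable injective. Finally, the dual of $\Sk_\cC(S^3)$ is the space of modified traces on the projective objects~\cite[Sec.~3]{CGP}. A nonzero one exists in the semisimple case, and in type~I by~\cite{GP,GKP}.
\end{proof}

\subsection{A trace identity}

Suppose that $\lambda$ satisfies~\eqref{eq.int} for some $j$. Applying that equation to $a_{(0)}n$ and to $na_{(0)}$, and using the antipode axiom, we get for $a\in\cA$
\begin{equation}\label{eq.move}
\begin{aligned}
n_{(-1)}\,\lambda(a\,n_{(0)})&=S(a_{(-1)})\,\lambda(a_{(0)}n),\\
n_{(-1)}\,\lambda(n_{(0)}a)&=S^{-1}(a_{(-1)})\,\lambda(n\,a_{(0)}).
\end{aligned}
\end{equation}
The next lemma is stated so that it also applies to other coactions.

\begin{lemma}\label{lem.trace}
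Let $\mathcal P\subset\UU$ be stable under $\Delta_1$ and under left and right multiplication by $A$ in the first factor. Let $\lambda\in\mathcal P^*$ satisfy $(1\otimes\lambda)\Delta_1(n)=\lambda(n)1$. Then $\lambda(xn)=\lambda(nS^2(x))$ for $x\in A$ and $n\in\mathcal P$.
\end{lemma}

\begin{proof}
The identities~\eqref{eq.move} hold here, with $\Delta_1$ in place of $D_j$ and $a\in A$. Fix $X\in\cC$ and write $Q=Q'\otimes Q''\in\End(X)\otimes A$. Put
\[
y=Q'\lambda(Q''n),\qquad y'=Q'\lambda(nQ''),\qquad z=\ra S(\rb)=S^{-1}(\ra)\rb,
\]
all in $\End(X)$. By naturality, $Q$ commutes with $\Delta_1(n)$. Apply $1\otimes\lambda$ to the two products. By~\eqref{eq.move} and~\eqref{eq.DQ},
\[
(1\otimes\lambda)(Q\,\Delta_1n)=\rb'\,yz\,S(\ra'),\qquad
(1\otimes\lambda)(\Delta_1n\;Q)=S^{-1}(\rb)\,zy'\,\ra=\rb\,zy'\,S(\ra).
\]
The map $w\mapsto\rb wS(\ra)$ is the action of $R$ on $X^*\otimes X$, so it is invertible. Hence $yz=zy'$. Now $z$ is the antipode of the Drinfeld element, so $z^{-1}yz=S^2(y)$. Since $(S^2\otimes S^2)Q=Q$, we obtain $Q'\lambda(nQ'')=Q'\lambda(S^{-2}(Q'')n)$. As $X$ varies, this is the claim.
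\end{proof}

\section{Webs}

In this section $\g$ is of type~I. We apply Section~\ref{sec.skein} to both $\cC$ and $\cC_0$. For $\cC_0$ it gives $\UU^0\subset\UU$, $\Phi_0$, $\cA^0$ and $\cN^0$.

Conjugation by the braiding $c^0$ makes sense on all of $\UU$. It defines $\sigma_j^0$ and $D_j^0$, and elements $x^{(j)}=\sigma_j^0(x\otimes1\otimes\dots\otimes1)$ for $x\in A$. Equation~\eqref{eq.dress} holds for them with $R_0$ in place of $R$. Lemma~\ref{lem.W}(1) holds for subspaces stable under $U_0$, with the same proof.

\subsection{Resolving a crossing}

\begin{definition}
A \emph{web} is a $\cC_0$-colored ribbon graph in the exterior of a braid, with one end at the gate, in which edges colored by $N^+$ or $N^-$ may also end on the strands of the braid. Such an end is a trivalent vertex, of sign $+$ or $-$.
\end{definition}

To evaluate a web, color the strands by the restrictions of $V_i\in\cC$. Label each vertex by the action map $N^\pm\otimes V_i\to V_i$, which is $U_0$-linear, and apply the Reshetikhin--Turaev functor of $\cC_0$. Let $\cW\subset\UU$ be the span of the entries of webs on the trivial braid. It is an algebra. By isotopy, it is normalized by the braids and twists of $\cC_0$. It is also normalized by $\kappa$ acting on any one strand, since $\kappa$ passes through a homogeneous vertex at the cost of a scalar.

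\begin{lemma}\label{lem.cross}
We have $c=c^0\Theta$, and the operator $\Theta$ on two adjacent strands is a unit of $\cW$.
\end{lemma}

\begin{proof}
The first statement is~\eqref{eq.Theta}. Let $\mathrm{act}:N^-\otimes Z\to Z$ be the action. Define $\delta:Y\to Y\otimes N^-$ by $\delta(v)=\sum\bar e_Iv\otimes f_I$, which is $U_0$-linear by~\eqref{eq.inv}. On $Y\otimes Z$ we have $\Theta=(1\otimes\mathrm{act})(\delta\otimes1)$, which is a rung ending at a $-$ vertex.

Put $\delta'=c^0_{Y,N^-}\delta$. Sliding the rung through the crossing gives, on $Z\otimes Y$,
\[
\Theta^*=c^0\Theta(c^0)^{-1}=\big(\mathrm{act}\circ(c^0_{N^-,Z})^{-1}\otimes1\big)(1\otimes\delta').
\]
Comparing the second tensor factors, we see that the components of $\delta'$ form a basis of $N^+$. So $\delta'$ is a $+$ vertex with its edge bent upwards, and the rung is a web. Finally $\Theta-1$ is nilpotent, so $\Theta^{-1}\in\cW$.
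\end{proof}

\subsection{Reduction to normal form}

Put $E=(N^+)^{(1)}\cdots(N^+)^{(g)}$ and $F=(N^-)^{(g)}\cdots(N^-)^{(1)}$. Both spaces are graded by the degrees on the $g$ strands. Let $\mathbf n\in\Z^g$ list the framings of $\beta$. For $\mathbf c\in\Z^g$ put $\kappa^{\mathbf c}=\kappa^{c_1}\otimes\dots\otimes\kappa^{c_g}$.

\begin{proposition}\label{prop.normal}
(1) $\cW=A^{(g)}\cdots A^{(1)}=\cA$.

(2) For every $\mathbf c\equiv\mathbf n\pmod2$, multiplication is a bijection
\[
E\otimes\cN^0\kappa^{\mathbf c}\otimes F\longrightarrow\cN.
\]
\end{proposition}

\begin{proof}
(1) Pull the edge at each vertex of a web to the gate, in front of the other strands. Do the same with each arc that passes behind a strand. This shows that $\cW$ is generated by the spaces $(N^\pm)^{(j)}$ and $(A^0)^{(j)}$. Since $A=N^+A^0N^-$ is an algebra, Lemma~\ref{lem.W}(1) gives
\[
\cW=A^{(g)}\cdots A^{(1)}=E\cA^0F.
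\]

By~\eqref{eq.dress} and $R=R_0\Theta$,
\[
x^{[j]}=\sum_I(\bar e_I\ad x)^{(j)}\,\Delta^{(j-1)}(f_I).
\]
The element $\Delta^{(j-1)}(f_I)$ is an entry of loops around the first $j-1$ strands, so it lies in the algebra $B=A^{[j-1]}\cdots A^{[1]}$. Since $\Theta$ is unipotent, $A^{[j]}B=A^{(j)}B$. Induction on $j$ gives $\cW=\cA$.

(2) Draw the framings of $\beta$ as kinks, and resolve all crossings by Lemma~\ref{lem.cross}. Each kink contains one pivot, and $\mathsf g=\mathsf g_0\kappa^{\pm1}$. Since $\kappa^{\pm2}\in A^0$, we get $\Phi=w\Psi$ with $w\in\cW$ and $\Psi=\Phi_0\kappa^{\mathbf c}$. The same argument applies to $\Phi^{-1}$, so $w$ is a unit. Therefore
\[
\cN=\cW\Psi=E\cA^0F\Psi.
\]
Dragging the $-$ vertices down their strands shows that $F\Psi\subset\cA^0\Psi F$. The reverse isotopy shows that $\Psi F\subset\cW\Psi$. Hence $\cN=E\cdot\cN^0\kappa^{\mathbf c}\cdot F$.

For independence we use the evaluation in $\UU$. Let $N^\pm$ act on each of the $g$ factors in the plain way. By~\eqref{eq.PBW}, multiplication $(N^+)^{\otimes g}\otimes\UU^0\otimes(N^-)^{\otimes g}\to\UU$ is then bijective. By~\eqref{eq.dress}, replacing the plain action on the $j$-th factor by $x^{(j)}$ changes this map by an invertible operator built from $R_0$. So $E\otimes\UU^0\otimes F\to\UU$ is bijective too.
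\end{proof}

The homomorphism $D_j^0$ is easy to describe on normal forms. For $x\in N^\pm$,
\begin{equation}\label{eq.D0}
D_j^0(x^{(j)})=x_1\otimes x_2^{(j)},\qquad
D_j^0(x^{(i)})=\begin{cases}
\ra_0\otimes(S^{-1}(\rb_0)\ad x)^{(i)},&i<j,\\
\rb_0\otimes(\ra_0\ad x)^{(i)},&i>j.
\end{cases}
\end{equation}
The last two formulas record the single crossing of the new curve with the edge colored by $N^\pm$. On $\cN^0$ the map $D_j^0$ is the coaction for $\cC_0$, and $D^0_j(\kappa^{\mathbf c})=\kappa^{c_j}\otimes\kappa^{\mathbf c}$. In particular $\cN$ is stable under $D_j^0$, and $D_j^0$ does not raise the degree of any vertex.

\subsection{Changing the braiding in the handle slides}

\begin{proposition}\label{prop.even}
A linear form $\lambda$ on $\cN$ is an integral if and only if it is $U_0$-invariant and
\begin{equation}\label{eq.int0}
(1\otimes\lambda)D_j^0(n)=\lambda(n)1\qquad(n\in\cN,\ 1\le j\le g).
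\end{equation}
\end{proposition}

\begin{proof}
Equation~\eqref{eq.int} says that each $\lambda\sigma_j$ satisfies the hypothesis of Lemma~\ref{lem.trace}. Equation~\eqref{eq.int0} says the same of each $\lambda\sigma_j^0$. Assume either one. The lemma then gives
\begin{equation}\label{eq.tr}
\lambda(an)=\lambda\big(n\,(\mathsf g\ad a)\big)
\end{equation}
for all $a$ in the spaces $A^{[j]}$, or for all $a$ in the spaces $A^{(j)}$. The set of $a$ satisfying~\eqref{eq.tr} for all $n$ is closed under products. By Proposition~\ref{prop.normal}(1), in both cases~\eqref{eq.tr} holds for all $a\in\cW$.

By Lemma~\ref{lem.cross}, $\sigma_j(m)=w_j\sigma_j^0(m)w_j^{-1}$ for a unit $w_j\in\cW$ of weight zero. So~\eqref{eq.tr} gives $\lambda\sigma_j=\lambda\sigma_j^0$. Thus~\eqref{eq.int} and~\eqref{eq.int0} are equivalent.

It remains to show that $U_0$-invariance and~\eqref{eq.tr} imply $U$-invariance. Let $x\in N_1^\pm$. By Lemma~\ref{lem.N}, $\Delta x=x\otimes1+\sum u_t\otimes x_t$ with $u_t\in\hat U_0$. Regard $x$ and $x_t$ as elements of $\cW$ through the iterated coproduct. Then
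\[
xn=x\ad n+\sum(u_t\ad n)x_t.
\]
By $U_0$-invariance, $\lambda((u_t\ad n)x_t)=\lambda(n\,(S(u_t)\ad x_t))$. In any Hopf algebra $S(x_1)\ad x_2=S^2(x)$, and here this reads $\sum S(u_t)\ad x_t=S^2(x)$. Hence
\[
\lambda(xn)=\lambda(x\ad n)+\lambda(nS^2(x)),
\]
and~\eqref{eq.tr} gives $\lambda(x\ad n)=0$. Since $U$ is generated by $U_0$ and $N_1^\pm$, we are done.
\end{proof}

\subsection{Proof of Theorem~\ref{thm.1}}

We solve~\eqref{eq.int0} using the normal form. The vector $\mathbf c\equiv\mathbf n\pmod2$ will be chosen later.

First we show that a solution is supported in top degree. Fix $j$, and let $\mathcal M$ be the span of the normal forms whose two vertices on the $j$-th strand have degree zero. By Lemma~\ref{lem.W}(1), the normal forms with degrees $(p,p')$ on that strand span $(N_p^+)^{(j)}\mathcal M(N_{p'}^-)^{(j)}$. By~\eqref{eq.D0}, the first factor of $D_j^0(m)$ lies in $\hat U_0$ for $m\in\mathcal M$.

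Apply~\eqref{eq.int0} to $n=e^{(j)}mf^{(j)}$. Take the $(I,J)$ component in the decomposition~\eqref{eq.PBW} of $\hat U$, and apply the counit. The result is
\[
\lambda\big((\partial_Ie)^{(j)}\,m\,(\partial_Jf)^{(j)}\big)=0\qquad\text{unless }I=J=\emptyset.
\]
By Lemma~\ref{lem.N}(2), $\lambda$ vanishes in all degrees $(p,p')\ne(s,s)$. This holds for every $j$. So $\lambda$ is determined by the form
\[
\lambda'(m)=\lambda(\mathbf e\,m\kappa^{\mathbf c}\,\mathbf f),\qquad m\in\cN^0,
\]
where $\mathbf e\in E$ and $\mathbf f\in F$ span the top degrees.

Conversely, let $\lambda'$ be any form on $\cN^0$, and extend it by zero in the other degrees. The elements $\mathbf e$ and $\mathbf f$ span one dimensional $U_0$-modules of opposite weights. So $\lambda$ is $U_0$-invariant exactly when $\lambda'$ is.

On normal forms that are not of top degree, both sides of~\eqref{eq.int0} vanish. On $\mathbf e\,m\kappa^{\mathbf c}\,\mathbf f$, each of the $2g$ vertices contributes a central factor $\varsigma^s\kappa^{\pm1}$, by~\eqref{eq.D0} and Lemma~\ref{lem.N}(1). Their product is $\kappa^{2\tau_j}$ for an integer $\tau_j$ that does not depend on $\mathbf c$. Hence~\eqref{eq.int0} is equivalent to
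\begin{equation}\label{eq.twisted}
(1\otimes\lambda')D_j^0(m)=\kappa^{-2\tau_j-c_j}\lambda'(m)\qquad(m\in\cN^0,\ 1\le j\le g).
\end{equation}

It remains to remove the powers of $\kappa$. Let $L$ be the linking matrix of the closure of $\beta$, whose diagonal is $\mathbf n$. The diagonal of a symmetric matrix over $\Z/2$ lies in its column space, so there is $v\in\Z^g$ with $Lv\equiv\mathbf n\pmod2$. We choose $c_j=(Lv)_j-2\tau_j$.

Grade $\cN^0\cong(\cO^0)^{\otimes g}$ by the eigenvalues $(z_1,\dots,z_g)$ of $\kappa$ on the simple colors of the meridians. The $j$-th attaching curve is homologous in $W$ to the sum of the meridians with coefficients $L_{ij}$. We orient the meridians accordingly. Adding this curve with a simple color on which $\kappa$ acts by $z$ therefore multiplies $z_i$ by $z^{L_{ij}}$. Put
\[
\lambda''(m)=z_1^{v_1}\cdots z_g^{v_g}\,\lambda'(m)
\]
for homogeneous $m$. Then~\eqref{eq.twisted} becomes $(1\otimes\lambda'')D_j^0(m)=\lambda''(m)1$, and $\lambda''$ is $U_0$-invariant exactly when $\lambda'$ is.

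By Proposition~\ref{prop.even}, $\lambda''\mapsto\lambda$ is a bijection from the integrals on $\cN^0$ to the integrals on $\cN$. It is the transpose of a linear surjection $\cN\to\cN^0$, which therefore induces an isomorphism $\cS\cong\cS^0$. Proposition~\ref{prop.surgery} completes the proof.\hfill\qed

\section{The dimension of the skein module}

\subsection{Proof of Theorem~\ref{thm.2}}

Now $\g$ is arbitrary again. By Proposition~\ref{prop.surgery}, it suffices to bound the dimension of any finite dimensional space $\mathcal L$ of integrals. For $m\ge0$ define
\[
\cR_m=\Big\{\sum_ia_i\otimes\lambda_i\in\cA\otimes\mathcal L\ \Big|\ \sum_i\lambda_i(na_i)=0\text{ for all }n\in\cN_m\Big\}.
\]
We say that a linear operator on $\cA$ has \emph{cost} $k$ if it maps $\cR_{m+k}$ to $\cR_m$ for all $m$. Costs add under composition, and the operators of a given cost form a vector space. There are three basic examples.
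\begin{itemize}
\item The action $u\,\ad$ has cost $0$, since integrals are invariant and $\cN_m$ is a submodule.
\item Left multiplication by an element of $\cA_k$ has cost $k$, since $\cN_m\cA_k\subset\cN_{m+k}$.
\item For $\psi\in\cO_k$, the operator $(\psi\otimes1)D_j$ has cost $\ell k$. This follows by applying $\psi\circ S$ to the second identity in~\eqref{eq.move} and using~\eqref{eq.growth}.
\end{itemize}

\begin{lemma}\label{lem.cost}
Let $N\ge1$, $\xi\in\cO_N^*$ and $1\le j\le g$. There is an operator of cost $(\ell c_0+1)N$ that sends $\Dr(\varphi)^{[j]}y$ to $\xi(\varphi)y$, for all $\varphi\in\cO_N$ and $y\in A^{[j+1]}\cdots A^{[g]}$.
\end{lemma}

\begin{proof}
By~\eqref{eq.dress} we have $D_j(y)=\rb\otimes(\ra\ad y)$. Together with~\eqref{eq.DDr}, this gives
\[
D_j\big(\Dr(\varphi)^{[j]}y\big)=\Dr(\varphi_1)\rb\otimes\ra\ad\big(\Dr(\varphi_2)^{[j]}y\big).
\]
For $\psi\in\cO_{c_0N}$, consider the operator
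\[
a\longmapsto\psi_2(S\rb')\ \ra'\ad\big((\psi_1\otimes1)D_j(a)\big).
\]
It has cost $\ell c_0N$. Since $\ra'\ra\otimes\rb S(\rb')=1\otimes1$, it sends $\Dr(\varphi)^{[j]}y$ to $\psi(\Dr\varphi_1)\Dr(\varphi_2)^{[j]}y$.

By Lemma~\ref{lem.nondeg}(2), every $\eta\in\cO_N^*$ has the form $\psi\circ\Dr$ for such a $\psi$. So for every $\eta$ there is an operator $T_\eta$ of cost $\ell c_0N$ with
\[
T_\eta\big(\Dr(\varphi)^{[j]}y\big)=\eta(\varphi_1)\Dr(\varphi_2)^{[j]}y.
\]
Let $\varphi^t$ be a basis of $\cO_N$ with dual basis $\eta_t$, and let $\xi\eta_t$ denote the convolution product. The operator $\sum_t\Dr^-(\varphi^t)^{[j]}\,T_{\xi\eta_t}$ has the required cost. It sends $\Dr(\varphi)^{[j]}y$ to
\[
\xi(\varphi_1)\big(\Dr^-(\varphi_2)\Dr(\varphi_3)\big)^{[j]}y=\xi(\varphi)y,
\]
because $Q^{-1}Q=1$.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm.2}]
Put $\gamma=g(\ell c_0+1)$. Choose $m_0$ such that no nonzero element of $\mathcal L$ vanishes on $\cN_{m_0}$. We claim that for all $N\ge1$,
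\begin{equation}\label{eq.zero}
\cR_{\gamma N+m_0}\cap(\cA_N\otimes\mathcal L)=0.
\end{equation}
Indeed, identify $\cA_N$ with $\cO_N^{\otimes g}$ by Lemma~\ref{lem.W}(2). A nonzero element of the intersection is sent to some $\lambda\ne0$ in $\mathcal L$ by a suitable $\xi_1\otimes\dots\otimes\xi_g\otimes1$. Applying Lemma~\ref{lem.cost} for $j=1,\dots,g$ in turn, we find that $1\otimes\lambda\in\cR_{m_0}$. This contradicts the choice of $m_0$.

By~\eqref{eq.zero}, $\cA_N\otimes\mathcal L$ embeds in the dual of $\cN_{\gamma N+m_0}$. Therefore
\[
\dim\mathcal L\cdot(\dim\cO_N)^g\le(\dim\cO_{\gamma N+m_0})^g.
\]
Iterate this along the sequence $N_0=1$, $N_{k+1}=\gamma N_k+m_0$, for which $N_k=O(\gamma^k)$. Lemma~\ref{lem.nondeg}(1) gives $(\dim\mathcal L)^k=O(\gamma^{dgk})$. Letting $k\to\infty$, we obtain
\[
\dim\mathcal L\le\gamma^{dg}\le\big((c_0+1)g\ell\big)^{dg}.\qedhere
\]
\end{proof}

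\subsection{Proof of Corollary~\ref{cor.dim}}

We have to compare $\cC_0$ with the standard categories for $\GL_N$. If a ribbon category is graded by a free abelian group $\Gamma$, its skein module is graded by $H_1(M;\Gamma)$. We use two observations about such a category.

First, suppose that we regard the objects as super vector spaces according to a parity $\Gamma\to\Z/2$, which changes the braiding and the pivot by signs. The skein module is unchanged. An isomorphism is given by multiplying each graph by the sign obtained from evaluating it in the symmetric category of super vector spaces, with each edge colored by a line of its parity.

Second, suppose that we multiply the braiding and the twist by a symmetric bicharacter of $\Gamma$ with monomial values. The dimension in each torsion degree is unchanged. Indeed, a graph of torsion degree has a rational linking number with its push-off. After adjoining roots of the variables, we multiply the graph by the corresponding value of the bicharacter. This carries one set of skein relations to the other.

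(1) Up to the signs of the first observation, $\cC_0$ is the product of the standard categories for $\GL_m$ at $q$ and for $\GL_n$ at $q^{-1}$. The skein module of a product is the tensor product of the skein modules. Now apply Theorem~\ref{thm.1}.

(2) Write $\Lambda=\Z\oplus\Lambda'$, where $\Lambda'$ has basis $a_1,\dots,a_r$. Take $\kk=k_\Lambda$ and $\Pi=\Z\times\Lambda$. A weight $(h_1,h_2)$ has parity $h_1\bmod2$, and the form is
\[
\big((h_1,h_2),(h_1',h_2')\big)=-h_1h_2'-h_2h_1'-2h_2h_2'.
\]
Assumption (a) holds for the substitution $q^{a_i}\mapsto1$, $q^{2a_ia_j}\mapsto q^{2\delta_{ij}}$. Assumption (b) holds for the sum of the four dimensional modules $V(0,1)$ and $V(0,a_i)$ of~\cite{GY}. By~\cite[Thm.~1.4]{GY}, the skein module of $\fsl_{2|1}$-webs over $k_\Lambda$ is the admissible skein module $\Sk_\cC(M)$. By Theorem~\ref{thm.1} it is isomorphic to $\Sk_{\cC_0}(M)$.

The category $\cC_0$ is graded by $y=h_1+2h_2$, with values in $\Gamma\cong\Z\oplus\Lambda'$. As a tensor category it is the product of the category for $\GL_2$ with that of $\Lambda'$-graded vector spaces. Its ribbon structure differs from the product one by a parity and a bicharacter, as in the two observations. So in each torsion degree, $\Sk_{\cC_0}(M)$ has the same dimension as $\Sk_{\GL_2}(M)\otimes\kk[H_1(M;\Lambda')]$.

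It remains to see that $\Sk_{\cC_0}(M)$ and $\Sk_{\GL_2}(M)$ vanish in the other degrees. The one dimensional module of weight $(0,1)$ is invertible of dimension one, and its double braiding with an object of degree $y$ is $q^{-2y}$. Let a graph have a degree that is not torsion. Then this degree has intersection number $y\ne0$ with some closed connected oriented surface. Create a small circle colored by the invertible module, sweep it across the surface using saddle moves, and remove it again. This shows that the graph equals $q^{\pm2y}$ times itself, so it is zero. The same argument, with the determinant, applies to $\GL_2$.

Finally, the torsion subgroup of $H_1(M;\Lambda')$ has order $|\mathrm{Tors}\,H_1(M;\Z)|^r$, and the formula follows.\hfill\qed

\end{document}
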